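\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,theorem}

\theoremstyle{change}
\theorembodyfont{\itshape}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{defn}[subsubsection]{Definition}
{\theorembodyfont{\rmfamily}
\newtheorem{remark}[subsubsection]{Remark}}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}%
{\baselineskip}{-1em}{\normalfont\normalsize\bfseries}}
\makeatother
\numberwithin{equation}{section}

\newenvironment{demo}{\noindent\textit{Proof.}}
{\hfill$\blacksquare$\par\medskip}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
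\newcommand{\gdim}{\operatorname{gdim}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\Jet}{\operatorname{Jet}}

\title{Uniform Point Counts over Arbitrarily Ramified Local Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove an upper bound of Lang--Weil type for the number of
  solutions of a system of equations in a finite quotient of the ring
  of integers of a local field. The constant depends neither on the
  residue characteristic nor on the ramification index. It follows
  that the integrals of $|f|^{-\sigma}$ over all finite extensions of
  $\bQ_p$ have a common bound when $\sigma$ is less than the log
  canonical threshold of $f$ modulo $p$, and have none when it is
  greater. In the corresponding half-plane, the Igusa zeta functions
  of increasingly ramified fields converge to the one in
  characteristic $p$. No resolution of singularities is used.
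\end{abstract}

\section*{Introduction}

Let $K$ be a nonarchimedean local field with ring of integers $\O$,
uniformizer $\pi$ and residue field $\bF_q$, and let $X$ be a closed
subscheme of $\bA^n_\bZ$. This paper concerns estimates for
$\#X(\O/\pi^m)$ and their dependence on $K$. For a fixed $K$ of
characteristic zero, Igusa's method \cite{Ig} gives the bound
$Cm^{n-1}q^{m(n-c)}$, where $c$ is the log canonical threshold of
$X_\bQ$. The work of Denef \cite{Den} and Pas \cite{Pas} makes such
computations uniform in $K$ once the residue characteristic $p$ is
large. Finer estimates, related to rational singularities, are due to
Aizenbud and Avni \cite{AA}, Glazer \cite{Gl}, and Cluckers, Glazer and
Hendel \cite{CGH}; see also the recent paper of Nguyen \cite{Ng}. As
far as I know, all these estimates either exclude finitely many $p$ or
allow the constant to depend on the ramification. There are
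integration theories that treat all fields of characteristic zero at
once \cite{CH}, \cite{Yin}, but they do not by themselves supply a
common bound.

The problem that remains is to find the correct estimate when $p$ is
arbitrary and the ramification index $e$ is unbounded. Here even the
exponent changes. The equation $x^2=p$ is smooth over $\bQ$, yet it has
$q^{\lfloor m/2\rfloor}$ solutions modulo $\pi^m$ as soon as $e\ge m$.
The classical method would call for a resolution of singularities over
$\bZ_p$, of the kind Cossart and Piltant \cite{CP} obtained for
arithmetic threefolds. For the limiting case $K=\bF_q((t))$, Glazer and
Hendel \cite{GH} obtained a positive lower bound for the exponent of
integrability without resolution.

We solve this problem in every dimension. Our main result (theorem
\ref{thm:main}) is that if $R=\O/\pi^m$ and $X\subseteq\bA^n_R$ is
defined by polynomials of degree at most $d$, then
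\begin{displaymath}
  \#X(R)\le C(n,d,\epsilon)\,|R|^\epsilon\,q^{\gdim X}
\end{displaymath}
for every $\epsilon>0$, where $\gdim X$ is the dimension of the
Greenberg transform of $X$. The point is that the constant does not
depend on $R$ or on the coefficients of the equations. B\'ezout's
theorem applied to the Greenberg transform gives only a factor that
grows at least exponentially in $m$, and says nothing when $q$ is
small. We deduce that the best exponent valid for all finite extensions
of $\bQ_p$ is given by the log canonical threshold of the reduction
modulo $p$ (corollary \ref{cor:threshold}). We also extend the
principle of close local fields of Deligne \cite{Del} and Kazhdan
\cite{Ka} to Igusa integrals with unbounded integrand (corollary
\ref{cor:close}). For complete intersections with $F$-regular reduction
the factor $|R|^\epsilon$ can be removed (theorem \ref{thm:Freg}),
which gives a version of the boundedness theorems of \cite{AA} and
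\cite{Gl} valid for arbitrary ramification.

Two limitations should be stated. Some factor growing with $m$ is
needed in general, as the equation $x_1\cdots x_n=0$ shows. One would
expect a power of $m$ to suffice, but I have not been able to prove
this. Nor do we prove that Igusa's zeta function is rational in
characteristic $p$.

In \S\ref{sec:chain} we compare the Greenberg transform with a jet
scheme and treat rings of bounded length. We then use Witt vectors to
turn a counting problem over a ring killed by a fixed power of $p$ into
one over $\bF_q[t]/t^m$, with more variables; this is in the spirit of
the Greenberg transform for imperfect residue fields \cite{BS}. The
main step is in \S\ref{sec:coordinates}. The integral of a logarithmic
Jacobian is always small, so a set of large measure contains a point at
which a long list of these Jacobians are all small. Coordinates that
nearly maximize the Jacobian at this point have nearly bounded partial
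derivatives. This is a finitary use of the idea behind Temkin's
K\"ahler seminorm \cite{Te}. In \S\ref{sec:estimate} we pass from first
derivatives to Taylor coefficients and obtain a large polydisc of
solutions. In small characteristic this passage is made by Frobenius
descent, which goes back to Cartier and is used in a similar way by
Christol and Dwork \cite{CD} and by Berthelot \cite{Be}. The
applications are in \S\ref{sec:igusa}.

\bigskip

\noindent\textit{Notation and Conventions.}
Local fields are nonarchimedean, of any characteristic. The residue
field of $K$ is $k$; it has $q$ elements and characteristic $p$. We
normalize $v(\pi)=1$ and $|a|=q^{-v(a)}$, and $\mu$ is the Haar measure
with $\mu(\O^n)=1$. A subscript $\nu$, as in $K_\nu$, $\O_\nu$, $k_\nu$
or $\mu_\nu$, refers to the unramified extension of degree $\nu$.

A \emph{finite chain ring} of length $m\ge1$ is a ring $R=\O/\pi^m$;
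its cardinality is $|R|=q^m$. A closed subscheme of $\bA^n_R$ is
\emph{of type $(n,d)$} if it is defined by polynomials
$f_1,\ldots,f_r\in\O[x]$ of degree at most $d$, where
$x=(x_1,\ldots,x_n)$. Since $\O$ is a principal ideal domain, we may
and do assume that $r\le\binom{n+d}{n}$.

For a closed subscheme $Y\subseteq\bA^n_k$ we write $\lct(Y)$ for the
log canonical threshold of the pair $(\bA^n_k,Y)$, defined by means of
all prime divisors on normal birational models. It is $0$ if
$Y=\bA^n_k$ and $\infty$ if $Y$ is empty. The scheme of
$k[t]/t^m$-valued points of $Y$ is $\Jet_{m-1}(Y)$.

\tableofcontents

\section{Finite Chain Rings}
\label{sec:chain}

\subsection{The Greenberg dimension.}

Let $R$ be a finite chain ring of length $m$, and let $\bar R$ be the
union of the $R_\nu$. Every element of $\bar R$ has a unique expansion
$\sum_{j<m}[a_j]\pi^j$ with $a_j\in\bar k$, where the brackets denote
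Teichm\"uller representatives. The digits of a sum or a product are
polynomials over $k$ in $p$-power roots of the digits of the terms.
Thus for $X\subseteq\bA^n_R$ the set $X(\bar R)$ is a Zariski closed
subset of $\bar k^{mn}$, defined over $k$, whose $k_\nu$-points form
$X(R_\nu)$. It is the set of points of the Greenberg transform of $X$
\cite{Gr}.

\begin{defn}
  The \emph{Greenberg dimension} $\gdim X$ is the dimension of
  $X(\bar R)$, or $-\infty$ if this set is empty.
\end{defn}

By the Lang--Weil estimate \cite{LW},
\begin{equation}
  \label{eq:gdim}
  \gdim X=\limsup_{\nu\to\infty}\frac{\log\#X(R_\nu)}{\nu\log q}.
\end{equation}

\begin{lemma}\label{lemma:jets}
  If $X_k$ is the reduction of $X$, then
  $\gdim X\le\dim\Jet_{m-1}(X_k)$.
\end{lemma}
\begin{demo}
  Let $P$ be the perfection of the polynomial ring over $k$ in
  variables $x_{ij}$, for $1\le i\le n$ and $0\le j<m$, and give
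  $x_{ij}$ weight $j$. The $\pi$-adically complete flat $\O$-algebra
  with reduction $P$ consists of the series $\sum[a_j]\pi^j$ with
  $a_j\in P$. Let $B$ be the set of series in which every monomial of
  $a_j$ has weight at most $j$. We have
  \begin{displaymath}
    [a]+[b]=[a+b]+\sum_{i\ge1}[c_i(a,b)]\pi^i
  \end{displaymath}
  with each $c_i$ homogeneous of degree one. So when elements of $B$
  are added, every carry has weight strictly less than the position it
  lands in. It follows that $B$ is an $\O$-algebra, and that the map
  $\sum[a_j]\pi^j\mapsto\sum a_j^{(j)}t^j$, where $a^{(j)}$ is the part
  of $a$ of weight $j$, is a ring homomorphism $B\to P[[t]]$ extending
  $\O\to k$.

  If $f$ is one of the equations of $X$, we can therefore write
  \begin{displaymath}
    f\Bigl(\sum_j[x_{1j}]\pi^j,\ldots,\sum_j[x_{nj}]\pi^j\Bigr)
    =\sum_j[F_j]\pi^j
  \end{displaymath}
  with $F_j$ of weight at most $j$. As $f$ varies, the $F_j$ with $j<m$
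  define $X(\bar R)$, and the $F_j^{(j)}$ define $\Jet_{m-1}(X_k)$.

  Let $\lambda\in\bar k^\times$ act on $x_{ij}$ by $\lambda^j$. For an
  irreducible component $Y$ of $X(\bar R)$, let $Z$ be the closure in
  $\bar k\times\bar k^{mn}$ of the set of $(\lambda,\lambda\cdot y)$
  with $\lambda\ne0$ and $y\in Y$. The weights are nonnegative, so the
  fiber of $Z$ over $0$ is nonempty, and hence has dimension $\dim Y$.
  The function $\lambda^jF_j(\lambda^{-1}\cdot x)$ vanishes on $Z$ and
  equals $F_j^{(j)}$ at $\lambda=0$. Thus this fiber lies in the jet
  scheme.
\end{demo}

We will combine this with the formula of Musta\c t\u a \cite{Mu},
proved over any perfect field by Zhu \cite{Zhu}: for a closed subscheme
$Y\subseteq\bA^n_k$,
\begin{equation}
  \label{eq:zhu}
  \lct(Y)=n-\sup_{m\ge1}\frac{\dim\Jet_{m-1}(Y)}{m}.
\end{equation}

\begin{cor}\label{cor:gdim-lct}
  $\gdim X\le m(n-\lct(X_k))$.
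\end{cor}

\subsection{Rings of bounded length.}

In mixed characteristic the equations of the Greenberg transform have
degrees that grow with $p$, so the next statement needs an argument.
The method is a standard one, cf.\ \cite{CDM}.

\begin{prop}\label{prop:short}
  Given $n$, $d$ and $m$ there is a constant $C$ such that
  $\#X(R)\le Cq^{\gdim X}$ for every finite chain ring $R$ of length
  $m$ and every $X$ of type $(n,d)$ over $R$.
\end{prop}
\begin{demo}
  Fix a formula in the language of rings with a constant $\pi$, having
  one distinguished variable and some parameters. We claim that the
  image in $\bar k$ of the subset of $\bar R$ that it defines is either
  infinite or of size at most $N$, where $N$ depends only on the
  formula and on $m$. If not, an ultraproduct $R^*$ of the rings
  $\bar R$ has a definable subset whose image in the residue field
  $\kappa$ is infinite with infinite complement. But $R^*$ is a
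  principal local ring of length $m$ and $\kappa$ is algebraically
  closed. By Cohen's structure theorem, $R^*$ can be identified with
  $\kappa^m$ in such a way that the ring operations and the residue map
  are definable in the field $\kappa$. The image in question is then
  finite or cofinite, a contradiction.

  Choose submodules $\bar R^n=V_0\supset\cdots\supset V_{mn}=0$ of the
  form $\bigoplus_j\pi^{m_j}\bar R$, with successive quotients of
  length one. A coset of $V_i$ is obtained by fixing $i$ of the digits.
  Set
  \begin{displaymath}
    \delta_i(a)=\dim\bigl(X(\bar R)\cap(a+V_i)\bigr).
  \end{displaymath}
  For $j\ge0$ let $Z_j$ be the set of cosets of $V_{i+1}$ in $a+V_i$ on
  which $\delta_{i+1}=j$, and put $\epsilon_j=0$ or $1$ according as
  $Z_j$ is finite or infinite. Projecting to the next digit shows that
  $\delta_i(a)$ is the maximum of $j+\epsilon_j$ over the $j$ for which
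  $Z_j$ is nonempty.

  The cosets of $V_{i+1}$ in $a+V_i$ are definably parametrized by
  $\bar k$. Using the claim and descending induction on $i$, we see
  that the finite $Z_j$ have bounded size, and that the condition
  $\delta_i(a)=j$ is expressed by a formula depending only on $n$, $d$,
  $m$, $i$ and $j$, with the coefficients of the equations as
  parameters. If $a\in R^n$, exactly $q$ of these cosets meet $R^n$, so
  at most $Nq^{\epsilon_j}$ members of $Z_j$ do, for a suitable
  $N=N(n,d,m)$. A second descending induction gives
  $\#(X(R)\cap(a+V_i))\le C_iq^{\delta_i(a)}$, and we take $i=0$.
\end{demo}

\subsection{Rings killed by a power of $p$.}

The next proposition will be applied when the ramification index is
comparable to the length.

\begin{prop}\label{prop:witt}
  Given $n$, $d$, $N$ and $p$ there are integers $n'$, $d'$ with the
  following property. If $R$ is a finite chain ring of length $m$ with
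  $p^NR=0$ and $X$ is of type $(n,d)$ over $R$, there are a scheme $Y$
  of type $(n',d')$ over $A=k[t]/t^m$ and a number $\rho>0$ such that
  \begin{displaymath}
    \#Y(A_\nu)=\rho^\nu\,\#X(R_\nu)\qquad\text{for all }\nu\ge1.
  \end{displaymath}
  In particular $\#Y(A)=\rho\,\#X(R)$ and
  $q^{\gdim Y}=\rho\,q^{\gdim X}$.
\end{prop}
\begin{demo}
  Set $Q=p^{N-1}$. Since $p^NR=0$, the ghost homomorphism
  \begin{displaymath}
    W_N(R)\to R,\qquad
    (a_0,\ldots,a_{N-1})\mapsto\sum_ip^ia_i^{Q/p^i}
  \end{displaymath}
  factors through $W_N(R/pR)$. The surjection $A\to R/pR$ sending $t$
  to $\pi$ then gives a homomorphism $W_N(A)\to R$ with
  $[t]\mapsto\pi^Q$. Extend it to
  \begin{displaymath}
    \psi:B=W_N(A)[y]/(y^Q-[t])\to R,\qquad y\mapsto\pi.
  \end{displaymath}
  The image contains $\pi$ and maps onto the perfect field $k$, so
  $\psi$ is surjective. Let $\fa$ be its kernel.

  As a $W_N(A)$-module $B$ is free of rank $Q$. The Verschiebung
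  therefore gives it a filtration with $NQ$ quotients, each a copy of
  $A$ on which $(a_0,a_1,\ldots)$ acts by $a_0^{p^i}$ for some $i<N$.
  For this action such a quotient is a $k[t]$-module with at most $Q$
  generators, and the same is then true of its submodules. Hence $\fa$
  is generated by $G=NQ^2$ elements $b_1,\ldots,b_G$.

  The same construction over $k_\nu$ yields a surjection
  $\psi_\nu:B_\nu\to R_\nu$ extending $\psi$. The filtration shows that
  $B_\nu$ is generated as a $B$-module by the Teichm\"uller
  representatives of a basis of $k_\nu/k$, since the $p^i$th powers of
  a basis again form a basis. Thus $B_\nu/\fa B_\nu$ has at most
  $|R|^\nu=|R_\nu|$ elements, so that $\ker\psi_\nu=\fa B_\nu$. As
  $|B_\nu|=|B|^\nu$, this kernel has $|\fa|^\nu$ elements.

  Lift the equations of $X$ to polynomials
  $\tilde f_1,\ldots,\tilde f_r\in B[x]$ of degree at most $d$, and
  consider the system
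  \begin{displaymath}
    \tilde f_i(x)=\sum_{g=1}^G\lambda_{ig}b_g\qquad(1\le i\le r)
  \end{displaymath}
  in the unknowns $x\in B_\nu^n$ and $\lambda\in B_\nu^{rG}$. In Witt
  coordinates $B_\nu=A_\nu^{NQ}$, and the ring operations are given by
  polynomials over $A$ that are independent of $\nu$ and have degrees
  bounded in terms of $N$ and $p$. So the system defines a scheme $Y$
  of bounded type over $A$. A point of $X(R_\nu)$ has $|\fa|^{n\nu}$
  lifts $x$, and each lift admits $(|B|^G/|\fa|)^{r\nu}$ choices of
  $\lambda$. This proves the formula with
  $\rho=|\fa|^{n-r}|B|^{rG}$, and the last assertion follows from
  \eqref{eq:gdim}.
\end{demo}

\section{Logarithmic Coordinates}
\label{sec:coordinates}

In this section we fix a local field $K$, an integer $m\ge1$, a scheme
$X$ of type $(n,d)$ over $R=\O/\pi^m$ with equations $f_1,\ldots,f_r$,
and an integer $M\ge2$. We assume that $X(R)$ is nonempty and let
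$S\subseteq\O^n$ be its inverse image, so that $\#X(R)=q^{mn}\mu(S)$.

\subsection{The integral of a logarithmic Jacobian.}

For $z=(z_1,\ldots,z_n)\in\O[x]^n$ we write
$J_z=\det(\partial z_i/\partial x_j)$.

\begin{lemma}\label{lemma:change}
  Suppose that the $z_i$ have degree at most $D$, where $D\ge1$. For
  every measurable $\phi:\O^n\to[0,\infty)$,
  \begin{displaymath}
    \int_{\O^n}\phi(z(a))\,|J_z(a)|\,d\mu(a)\le D^n\int_{\O^n}\phi\,d\mu.
  \end{displaymath}
\end{lemma}
\begin{demo}
  By the inverse function theorem, the set where $J_z\ne0$ is a
  countable disjoint union of balls on each of which $z$ is injective
  and multiplies measures by $|J_z|$. By B\'ezout's theorem, a fiber of
  $z$ has at most $D^n$ points in this set.
\end{demo}

\begin{cor}\label{cor:log}
  For an integer $b\ge0$, the integral of $|J_z|/|z_1\cdots z_n|$ over
  the set of $a\in\O^n$ such that $v(z_i(a))\le b$ for all $i$ is at
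  most $D^n(b+1)^n$.
\end{cor}
\begin{demo}
  The integral of $|y|^{-1}$ over each of the sets $v(y)=0,\ldots,b$ is
  less than $1$.
\end{demo}

\subsection{Derivations and Frobenius descent.}

Suppose $J_z\ne0$. Set $u_z=z_1\cdots z_nJ_z$ and $A_z=\O[x,1/u_z]$.
The formula
\begin{equation}
  \label{eq:E}
  E_ig=z_i\,J_{(z_1,\ldots,z_{i-1},g,z_{i+1},\ldots,z_n)}/J_z
\end{equation}
defines an $\O$-derivation of $A_z$, namely
$z_i\,\partial/\partial z_i$. A $K$-derivation of $K(x)$ is determined
by its values on the $z_j$, so the $E_i$ commute. We say that
$g\in A_z$ has \emph{height at most $H$} if $g=P/u_z^c$ with
$P\in\O[x]$, $\deg P\le H$ and $0\le c\le H$. The height of $E_ig$ is
bounded in terms of $n$, the degrees of the $z_j$ and the height of
$g$.

If $K$ has characteristic $p$, we put
\begin{displaymath}
  \Pi_\alpha=\prod_{i=1}^n\bigl(1-(E_i-\alpha_i)^{p-1}\bigr)
  \qquad\text{for }\alpha\in\{0,\ldots,p-1\}^n.
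\end{displaymath}

\begin{lemma}\label{lemma:descent}
  Suppose that $K$ has characteristic $p$. For $g\in A_z$ there are
  unique elements $g_{j\alpha}\in A_z$ such that
  \begin{displaymath}
    g=\sum_\alpha\Pi_\alpha g,\qquad
    \Pi_\alpha g=\sum_{j=0}^{p-1}\pi^jz^\alpha g_{j\alpha}^p.
  \end{displaymath}
  Their heights are bounded in terms of $n$, $p$, the degrees of the
  $z_i$ and the height of $g$.
\end{lemma}
\begin{demo}
  The derivation $E_i^p-E_i$ kills every $z_j$, so it is zero. The
  $\Pi_\alpha$ are therefore the projectors onto the joint eigenspaces
  of the $E_i$, and their sum is the identity. The element
  $z^{-\alpha}\Pi_\alpha g$ has bounded height and is killed by the
  $E_i$, hence by the $\partial/\partial x_i$. Write it as
  $P/u_z^{pc}$ with $c$ and $\deg P$ bounded. Then $P$ lies in
  $\O[x_1^p,\ldots,x_n^p]$. Since $\O=k[[\pi]]$ with $k$ perfect, we
  have $P=\sum_{j<p}\pi^jP_j^p$ with $P_j\in\O[x]$ of degree at most
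  $\deg P$, and we take $g_{j\alpha}=P_j/u_z^c$. Uniqueness holds
  because $\pi$ is not a $p$th power in $K(x)$.
\end{demo}

\begin{defn}\label{defn:G}
  An \emph{elementary operation} on $A_z$ is one of the $E_i$ or, if
  $K$ has characteristic $p<M$, one of the maps $g\mapsto g_{j\alpha}$.
  We denote by $\cG(z)$ the set of elements obtained from
  $x_1,\ldots,x_n,f_1,\ldots,f_r$ by at most $M(nM+1)$ elementary
  operations.
\end{defn}

The cardinality of $\cG(z)$ and the heights of its elements are bounded
in terms of $n$, $d$, $M$ and the degrees of the $z_i$. These bounds do
not involve $p$, since lemma \ref{lemma:descent} is used only when
$p<M$.

\subsection{Choice of coordinates.}

We now look for a point of $S$ and a system of coordinates in which the
$E_i$ are nearly bounded on $\cG(z)$.

\begin{prop}\label{prop:coordinates}
  For every integer $L\ge1$ there is a constant $C=C(n,d,M,L)\ge1$ with
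  the following property. Set $\Theta=Cm^n/\mu(S)$. There are $a\in S$
  and $z\in\O[x]^n$ such that $u_z(a)\ne0$ and
  \begin{enumerate}
  \item[(i)] $|J_z(a)|\le\Theta\,|z_1(a)\cdots z_n(a)|$;
  \item[(ii)] $|E_ig(a)|\le\Theta^{1/L}\max(|g(a)|,q^{-m})$ for all $i$
    and all $g\in\cG(z)$.
  \end{enumerate}
\end{prop}
\begin{demo}
  We construct finite sets $\Phi_0\subseteq\cdots\subseteq\Phi_L$ of
  polynomials in $\O[x]$ and integers $h_0\le\cdots\le h_L$. Let
  $\Phi_0$ consist of the $x_i$ and the $x_i+1$, and let $h_0=0$. Given
  $\Phi_l$ and $h_l$, let $H_l\ge1$ bound the heights of all elements
  of $\cG(z)$, for all $z\in\Phi_l^n$ with $J_z\ne0$. Write each of
  these elements as $P/u_z^c$ with $\deg P\le H_l$ and $c\le H_l$, and
  put
  \begin{displaymath}
    h_{l+1}=2nH_lh_l+1.
  \end{displaymath}
  Let $\Phi_{l+1}$ consist of $\Phi_l$, all the $u_z$, and all the
  polynomials $P$ and $P+\pi^{h_{l+1}m}$. By induction, $h_L$, the
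  cardinality of $\Phi_L$ and the degrees of its elements are bounded
  in terms of $n$, $d$, $M$ and $L$.

  For $a\in\O^n$ let $w_l(a)$ be the maximum of
  $|J_z(a)|/|z_1(a)\cdots z_n(a)|$ over the $z\in\Phi_l^n$ such that
  $v(z_i(a))\le h_lm$ for all $i$. One of $a_i$ and $a_i+1$ is a unit,
  so
  \begin{displaymath}
    1\le w_0(a)\le w_1(a)\le\cdots\le w_L(a).
  \end{displaymath}
  By corollary \ref{cor:log} the integral of $w_L$ is at most $Cm^n$
  for a suitable $C$. We can thus pick $a\in S$ with $w_L(a)\le\Theta$,
  and then $l<L$ with $w_{l+1}(a)\le\theta w_l(a)$, where
  $\theta=\Theta^{1/L}$. Let $z\in\Phi_l^n$ realize $w_l(a)$. Then (i)
  holds. Since $w_l(a)\ge1$ we have $v(J_z(a))\le nh_lm$, and so
  \begin{equation}
    \label{eq:u}
    v(u_z(a))\le2nh_lm.
  \end{equation}

  Suppose that $F\in\Phi_{l+1}$ and $v(F(a))\le h_{l+1}m$. By
  \eqref{eq:E}, replacing $z_i$ by $F$ multiplies the logarithmic
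  Jacobian by $E_iF/F$. The new system is one of those in the
  definition of $w_{l+1}(a)$, so
  \begin{equation}
    \label{eq:F}
    |E_iF(a)|\le\theta|F(a)|.
  \end{equation}
  By \eqref{eq:u} this applies to $F=u_z$. Now let $g=P/u_z^c$ be an
  element of $\cG(z)$. Apply \eqref{eq:F} to $P$ if
  $v(P(a))\le h_{l+1}m$, and to $P+\pi^{h_{l+1}m}$ otherwise. In both
  cases we get $|E_iP(a)|\le\theta\max(|P(a)|,q^{-h_{l+1}m})$. From
  \begin{displaymath}
    E_ig=\frac{E_iP}{u_z^c}-cg\,\frac{E_iu_z}{u_z}
  \end{displaymath}
  we conclude that
  $|E_ig(a)|\le\theta\max(|g(a)|,q^{-h_{l+1}m}|u_z(a)|^{-c})$. By
  \eqref{eq:u} and the choice of $h_{l+1}$, the second term is at most
  $q^{-m}$. This proves (ii).
\end{demo}

\section{The Uniform Estimate}
\label{sec:estimate}

\subsection{Taylor coefficients.}

Keep the notation of \S\ref{sec:coordinates}, let $a$ and $z$ be as in
proposition \ref{prop:coordinates}, and set $\theta=\Theta^{1/L}\ge1$.
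Since $J_z(a)\ne0$ there is a unique
$\xi\in K[[T_1,\ldots,T_n]]^n$ such that
\begin{equation}
  \label{eq:xi}
  \xi(0)=a,\qquad z_i(\xi)=z_i(a)(1+T_i).
\end{equation}
For $g\in A_z$ we write $g(\xi)=\sum_I\tau_I(g)T^I$. Put
$\Lambda=|(M-1)!|^{-1}$ if $K$ has characteristic zero, and $\Lambda=1$
otherwise.

\begin{lemma}\label{lemma:taylor}
  If $g$ is one of $x_1,\ldots,x_n,f_1,\ldots,f_r$ and $|I|<M$, then
  \begin{displaymath}
    |\tau_I(g)|\le\Lambda\,\theta^{nM^2}\max(|g(a)|,q^{-m}).
  \end{displaymath}
\end{lemma}
\begin{demo}
  Write $\|h\|=\max(|h(a)|,q^{-m})$, so that
  $\|E_ih\|\le\theta\|h\|$ for $h\in\cG(z)$.

  Suppose first that $(M-1)!\ne0$ in $K$. Under $h\mapsto h(\xi)$ the
  derivation $E_i$ becomes $(1+T_i)\,\partial/\partial T_i$, as one
  checks on the $z_j$. Therefore
  \begin{displaymath}
    I!\,\tau_I(g)=
    \Bigl(\prod_iE_i(E_i-1)\cdots(E_i-I_i+1)\,g\Bigr)(a).
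  \end{displaymath}
  The right side has absolute value at most $\theta^{|I|}\|g\|$, and
  $I!$ divides $(M-1)!$. The assertion follows.

  Suppose now that $K$ has characteristic $p<M$. Let $l_0$ be the least
  integer with $p^{l_0}\ge M$; then $l_0\le M$ and $p^{l_0}<M^2$. If
  $h$ is obtained from $g$ by fewer than $l_0$ elementary operations,
  then $|\Pi_\alpha h(a)|\le\theta^{n(p-1)}\|h\|$. For fixed $\alpha$,
  the nonzero terms $\pi^jz(a)^\alpha h_{j\alpha}(a)^p$ of
  $\Pi_\alpha h(a)$ have valuations that are distinct modulo $p$. Hence
  \begin{equation}
    \label{eq:step}
    |\pi^jz(a)^\alpha h_{j\alpha}(a)^p|\le\theta^{n(p-1)}\|h\|.
  \end{equation}

  We claim that for $l\le l_0$, $g$ is a sum of terms $y\,h^{p^l}$ in
  which $y$ is a monomial in $\pi,z_1,\ldots,z_n$, the element $h$ is
  obtained from $g$ by $l$ elementary operations, and
  \begin{displaymath}
    |y(a)h(a)^{p^l}|\le\theta^{n(p^l-1)}\|g\|.
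  \end{displaymath}
  This is clear for $l=0$. To pass from $l$ to $l+1$, expand $h$ by
  lemma \ref{lemma:descent}. Since $|y(a)|\le1$, \eqref{eq:step} bounds
  each new term at $a$ by
  \begin{displaymath}
    |y(a)|\,\theta^{n(p-1)p^l}\|h\|^{p^l}
    \le\theta^{n(p-1)p^l}\max\bigl(|y(a)h(a)^{p^l}|,q^{-m}\bigr)
    \le\theta^{n(p^{l+1}-1)}\|g\|,
  \end{displaymath}
  which proves the claim.

  Take $l=l_0$. The series $h(\xi)^{p^{l_0}}$ is congruent to its
  constant term modulo terms of degree at least $M$, and $y(\xi)$ is
  $y(a)$ times a monomial in the $1+T_i$. So for $|I|<M$, $\tau_I(g)$
  is an integral linear combination of the numbers
  $y(a)h(a)^{p^{l_0}}$, and the claim gives the required bound.
\end{demo}

\subsection{A polydisc of solutions.}

Truncating $\xi$ gives a family of solutions that persists over every
unramified extension, and so bounds $\gdim X$ from below.

\begin{prop}\label{prop:polydisc}
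  There is a constant $C=C(n,d,M)$ such that if $m\ge M$, then
  \begin{displaymath}
    \#X(R)\le C\Lambda^n\,|R|^{4n/M}\,q^{\gdim X}.
  \end{displaymath}
\end{prop}
\begin{demo}
  Apply the preceding constructions with $L=2n^2M^3$. Set
  $\beta=\Lambda\theta^{nM^2}\ge1$, and let $b$ be the least integer
  with $q^b\ge\beta q^{m/M}$. Let $\varphi(T)$ be the polynomial map
  obtained from $\xi(\pi^bT)$ by deleting the terms of degree at least
  $M$.

  The polynomials in which the coefficient of $T^I$ has absolute value
  at most $q^{-m|I|/M}$ for all $I$ form an $\O$-subalgebra of $\O[T]$.
  By lemma \ref{lemma:taylor} it contains the components of $\varphi$,
  and hence each $f_i(\varphi)$. The coefficients of $f_i(\varphi)$ in
  degrees at least $M$ are therefore divisible by $\pi^m$. The
  remaining coefficients are those of $f_i(\xi(\pi^bT))$. They too are
  divisible by $\pi^m$, by lemma \ref{lemma:taylor} and the fact that
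  $a\in S$. Thus for every $\nu$, $\varphi$ maps $\O_\nu^n$ into the
  inverse image $S_\nu$ of $X(R_\nu)$.

  Let $\gamma=v(J_\varphi(0))$. Differentiating \eqref{eq:xi} and using
  (i) of proposition \ref{prop:coordinates}, we find
  \begin{equation}
    \label{eq:gamma}
    q^\gamma=q^{nb}\,\frac{|J_z(a)|}{|z_1(a)\cdots z_n(a)|}
    \le q^{nb}\,\Theta.
  \end{equation}
  The polynomial $J_\varphi$ has degree at most $nM$ and has a
  coefficient of valuation $\gamma$. Dividing by a coefficient of least
  valuation and reducing modulo $\pi$, we see that
  $v(J_\varphi)\le\gamma$ on a subset of $\O_\nu^n$ of measure at least
  $1-nMq^{-\nu}$. Lemma \ref{lemma:change}, applied over $K_\nu$ to
  $\varphi$ and the characteristic function of $S_\nu$, now gives
  \begin{displaymath}
    \mu_\nu(S_\nu)\ge M^{-n}(1-nMq^{-\nu})\,q^{-\nu\gamma}.
  \end{displaymath}
  By \eqref{eq:gdim} it follows that $\gdim X\ge mn-\gamma$. Together
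  with \eqref{eq:gamma} and the choice of $b$, this yields
  \begin{displaymath}
    \frac{\#X(R)}{q^{\gdim X}}\le\mu(S)\,q^\gamma
    \le\mu(S)\Theta\cdot q^n\cdot\Lambda^n\cdot\theta^{n^2M^2}
    \cdot|R|^{n/M}.
  \end{displaymath}

  It remains to bound three of these factors by a constant times
  $|R|^{n/M}$. The first, $\mu(S)\Theta$, is a constant times $m^n$,
  and $|R|\ge2^m$. For $q^n$ we use $m\ge M$. Finally
  $\mu(S)\ge|R|^{-n}$ and $m\le|R|$, so $\Theta$ is at most a constant
  times $|R|^{2n}$, while $\theta^{n^2M^2}=\Theta^{1/(2M)}$.
\end{demo}

\subsection{The main theorem.}

The factor $\Lambda$ is harmful only if $p$ is small and the
ramification index is at least a fixed fraction of $m$. This is exactly
the situation of proposition \ref{prop:witt}.

\begin{thm}\label{thm:main}
  For all $n$, $d\ge1$ and $\epsilon>0$ there is a constant
  $C=C(n,d,\epsilon)$ such that
  \begin{displaymath}
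    \#X(R)\le C\,|R|^\epsilon\,q^{\gdim X}
  \end{displaymath}
  for every finite chain ring $R$ and every $X$ of type $(n,d)$ over
  $R$.
\end{thm}
\begin{demo}
  We may assume that $X(R)$ is nonempty. Fix an integer $M\ge2$ with
  $5n/M\le\epsilon$. Proposition \ref{prop:short} deals with the rings
  of length $m<M$, so suppose that $m\ge M$. If $K$ has positive
  characteristic, then $\Lambda=1$ and proposition \ref{prop:polydisc}
  applies. This proves the theorem, for all $n$, $d$ and $\epsilon$,
  for the rings $k[t]/t^m$.

  Suppose that $K$ has characteristic zero and ramification index $e$.
  Then $\Lambda\le q^{eM}$, and $\Lambda=1$ if $p\ge M$. So if $p\ge M$
  or $m\ge eM^2$, we have $\Lambda\le|R|^{1/M}$ and proposition
  \ref{prop:polydisc} again suffices.

  In the remaining case $p<M$ and $p^NR=0$ with $N=M^2$. Proposition
  \ref{prop:witt} provides a scheme $Y$ over $A=k[t]/t^m$, whose type
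  is bounded in terms of $n$, $d$ and $M$, such that
  $\#X(R)/q^{\gdim X}=\#Y(A)/q^{\gdim Y}$. Since $|A|=|R|$, the
  assertion follows from the case already proved.
\end{demo}

Combining this with corollary \ref{cor:gdim-lct}, we obtain:

\begin{cor}\label{cor:lct}
  With the same constant, $\#X(R)\le C\,|R|^{n-\lct(X_k)+\epsilon}$.
\end{cor}

\begin{cor}
  Let $X$ be a nonempty closed subscheme of $\bA^n_\bZ$, and set
  $c=\inf_p\lct(X_{\bF_p})$. For every $\epsilon>0$ there is a constant
  $C$ such that for every number field $F$ and every nonzero ideal
  $\fa\subseteq\O_F$ with $\omega$ distinct prime factors,
  \begin{displaymath}
    \#X(\O_F/\fa)\le C^\omega\,|\O_F/\fa|^{n-c+\epsilon}.
  \end{displaymath}
  This is false if $c$ is replaced by any larger number.
\end{cor}
\begin{demo}
  The bound follows from corollary \ref{cor:lct} and the Chinese
  remainder theorem. Every ring $\bF_{p^\nu}[t]/t^m$ is of the form
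  $\O_F/\fa$ with $\omega=1$, so the last assertion follows from
  \eqref{eq:gdim} and \eqref{eq:zhu}.
\end{demo}

\section{Igusa Integrals}
\label{sec:igusa}

\subsection{The uniform threshold.}

For $f\in\O[x]$, Igusa's zeta function is
\begin{displaymath}
  Z_K(f,s)=\int_{\O^n}|f|^s\,d\mu
  =\sum_{m\ge0}\mu\{v(f)=m\}\,q^{-ms}.
\end{displaymath}
Suppose that $f$ has degree at most $d$ and that its reduction $\bar f$
is not constant. Let $c=\lct(\bar f)$ be the threshold of the
hypersurface $\bar f=0$. Corollary \ref{cor:lct} says that
\begin{equation}
  \label{eq:sublevel}
  \mu\{v(f)\ge m\}\le C(n,d,\epsilon)\,q^{-m(c-\epsilon)}.
\end{equation}

\begin{cor}\label{cor:threshold}
  Suppose that $f\in\bZ_p[x]$ has nonconstant reduction, and let $K$
  run through all finite extensions of $\bQ_p$. Then
  \begin{displaymath}
    \sup_K\int_{\O_K^n}|f|^{-\sigma}\,d\mu
  \end{displaymath}
  is finite if $\sigma<\lct(\bar f)$ and infinite if
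  $\sigma>\lct(\bar f)$.
\end{cor}
\begin{demo}
  If $\sigma=c-2\epsilon$ with $\epsilon>0$, then \eqref{eq:sublevel}
  bounds the integral by $C\sum_m2^{-m\epsilon}$. If $\sigma>c$, then
  by \eqref{eq:zhu} there is an $m$ such that the $(m-1)$st jet scheme
  $Y$ of $\bar f=0$ has dimension greater than $m(n-\sigma)$. When $K$
  has ramification index at least $m$, we have $\O_K/\pi^m=k[t]/t^m$,
  and the integral is at least $q^{m(\sigma-n)}\#Y(k)$. This is
  unbounded as $k$ varies.
\end{demo}

\subsection{Close local fields.}

A totally ramified extension $K$ of $W(k)[1/p]$ of degree $e$ satisfies
$\O/\pi^e\simeq k[t]/t^e$. For $\operatorname{Re}s\ge0$ it follows at
once that $Z_K(f,s)$ tends to $Z_{k((t))}(\bar f,s)$ as $e\to\infty$.
For $\operatorname{Re}s<0$ one needs uniform integrability, which is
what \eqref{eq:sublevel} provides.

\begin{cor}\label{cor:close}
  Suppose that $f\in W(k)[x]$ has degree at most $d$ and nonconstant
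  reduction. For every $\epsilon>0$ there is a constant
  $C=C(n,d,\epsilon)$ such that for every totally ramified extension
  $K$ of $W(k)[1/p]$ of degree $e$,
  \begin{displaymath}
    \bigl|Z_K(f,s)-Z_{k((t))}(\bar f,s)\bigr|\le Cq^{-e\epsilon}
    \qquad\text{if }\operatorname{Re}s\ge-\lct(\bar f)+2\epsilon.
  \end{displaymath}
\end{cor}
\begin{demo}
  The terms with $m<e$ in the two series agree. By
  \eqref{eq:sublevel}, the $m$th term of either series has modulus at
  most $C(n,d,\epsilon)q^{-m\epsilon}$.
\end{demo}

\subsection{$F$-regular reduction.}

Let $k_0$ be a finite field, and let $X_0\subseteq\bA^n_{k_0}$ be a
complete intersection of dimension $n-r$, defined by polynomials
$\bar f_1,\ldots,\bar f_r$ of degree at most $d$. Consider any local
field $K$ whose residue field contains $k_0$, and any lifts
$f_i\in\O[x]$ of degree at most $d$. If $X$ is the scheme they define,
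we set
\begin{displaymath}
  h_m=\#X(\O/\pi^m)/q^{m(n-r)}.
\end{displaymath}

\begin{thm}\label{thm:Freg}
  Suppose that $X_0$ is strongly $F$-regular. There are constants $C$
  and $\eta>0$, independent of $K$ and of the lifts, such that
  \begin{displaymath}
    h_m\le C\qquad\text{and}\qquad|h_{m+1}-h_m|\le Cq^{-\eta m}
  \end{displaymath}
  for all $m\ge1$.
\end{thm}
\begin{demo}
  Let $Y$ be defined by the $f_i$ and the fourth powers of the
  $r\times r$ minors of their Jacobian matrix $f'$. Define $Y_0$ over
  $k_0$ in the same way. We first show that $\lct(Y_0)>r$.

  At a closed point $y$ of $Y_0$ the scheme $X_0$ is normal, and hence
  generically smooth. Some minor $\Delta$ is therefore nonzero in the
  domain $\O_{X_0,y}$. By strong $F$-regularity and Fedder's
  description of the Frobenius splittings of a complete intersection
  \cite{Fed}, there is a power $Q>1$ of $p$ such that
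  \begin{displaymath}
    g=\Delta^4(\bar f_1\cdots\bar f_r)^{Q-1}\notin\fm_y^{[Q]}.
  \end{displaymath}
  The pair $(\bA^n,\operatorname{div}(g)/(Q-1))$ is then $F$-pure on a
  neighborhood of $y$, and so is log canonical there
  \cite[Th.~3.3]{HW}. Since $g$ lies in the $(r(Q-1)+1)$st power of the
  ideal of $Y_0$, the threshold of $Y_0$ on this neighborhood is at
  least $r+1/(Q-1)$. Finitely many such neighborhoods cover $Y_0$, so
  $\lct(Y_0)\ge r+2\eta$ for some $\eta>0$. By \eqref{eq:zhu} this
  remains true over $k$. If $N_m\subseteq\O^n$ is the inverse image of
  $Y(\O/\pi^m)$, corollary \ref{cor:lct} gives
  \begin{equation}
    \label{eq:singular}
    q^{mr}\mu(N_m)\le Cq^{-\eta m}.
  \end{equation}

  Let $S_m$ be the inverse image of $X(\O/\pi^m)$, so that
  $h_m=q^{mr}\mu(S_m)$. Let $j(a)$ be the least valuation of an
  $r\times r$ minor of $f'(a)$, and let $U_m$ be the set where
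  $2j(a)<m$. Suppose $a\in S_m\cap U_m$, and put $j=j(a)$. The function
  $j(\cdot)$ is constant on the ball $a+\pi^{m-j}\O^n$, and
  \begin{displaymath}
    f(a+\pi^{m-j}y)\equiv f(a)+\pi^{m-j}f'(a)y\pmod{\pi^{m+1}}.
  \end{displaymath}
  By Cramer's rule the image of $\pi^{m-j}f'(a)$ contains $\pi^m\O^r$.
  So within this ball, $S_{m+1}$ has $q^{-r}$ times the measure of
  $S_m$. Summing over the balls, we get
  $\mu(S_{m+1}\cap U_m)=q^{-r}\mu(S_m\cap U_m)$. Thus $U_m$ contributes
  nothing to $h_{m+1}-h_m$.

  Outside $U_m$ we have $4j(a)\ge m+1$, so that
  $S_m\setminus U_m\subseteq N_m$ and
  $S_{m+1}\setminus U_m\subseteq N_{m+1}$. The second inequality of the
  theorem now follows from \eqref{eq:singular}. The first follows by
  summation, since $h_1$ is bounded by proposition \ref{prop:short}.
\end{demo}

\begin{remark}
  In particular the density $\lim_mh_m$ exists and is bounded
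  independently of $K$. If the $f_i$ have coefficients in $W(k)$ and
  $K$ is totally ramified of degree $e$ over $W(k)[1/p]$, then $h_e$ is
  the same for $K$ and for $k((t))$. The two densities therefore differ
  by $O(q^{-\eta e})$.
\end{remark}

\end{document}
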